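\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Coro}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}

\title{Supercritical Ising currents with arbitrary sources\\ and frustrated lattice gauge theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for $d\geq 3$ and every $\beta>\beta_c$, the loop and random current representations of the Ising model on $\Z^d$ mix exponentially fast, uniformly over all sets of sources and all couplings at least $\beta$. The sources may be anywhere in the bulk and may have any density. By duality, frustration does not slow down the three-dimensional $\Z_2$ lattice gauge theory above the critical temperature of the unfrustrated model: a logarithmic Sobolev inequality holds uniformly over all boundary conditions and all plaquette couplings in $[-K,K]$ if and only if $K$ is below the deconfinement point. The main step is a correlation inequality, valid on every graph, which bounds a truncated correlation with sources by a quantity that does not involve the sources. It also gives a short derivation of the exponential decay of truncated correlations, due to Duminil-Copin, Goswami and Raoufi, from Bodineau's slab theorem and Griffiths' inequalities.
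\end{abstract}

\section{Introduction}

Below the critical temperature, each pure phase of the Ising model on $\Z^d$ has exponentially decaying truncated correlations. For $d\geq 3$ this was proved by Duminil-Copin, Goswami and Raoufi \cite{DGR20}, starting from the slab theorem of Bodineau \cite{Bod05}. Two recent works study the same regime through graphical expansions. Hansen and Klausen \cite{HK26} deduced from \cite{DGR20} uniqueness and mixing for the loop $O(1)$ model and the random current. Gunaratnam, Panagiotis, Panis and Severo \cite{GPPS26} proved local uniqueness for the double random current, uniformly in the sources on the boundary of a box, and obtained from it a simpler proof of \cite{DGR20} and exponential ratio mixing.

The mixing statements of \cite{GPPS26} use a bulk free of sources. Sources in the bulk are not a perturbation: if every vertex is a source, the loop model describes the Ising model in the imaginary field $i\pi/2$, and its configurations of lowest order are dimer coverings. They also have a direct meaning. In three dimensions, the loop model with bulk sources is dual to the $\Z_2$ gauge theory with couplings of both signs, the sources being the frustrated cubes. With random signs this is the random-plaquette gauge model \cite{WHP03}.

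For spin systems, it is known that disorder does not destroy mixing above the critical temperature of the pure ferromagnet. For couplings of arbitrary sign this follows by comparison with the random cluster model, see \cite{New97}, and for arbitrary external fields it is a theorem of Ding, Song and Sun \cite{DSS23}. The purpose of this paper is to prove the corresponding statement for loops, currents and gauge fields. The percolation comparison does not suffice here, because the relevant clusters are infinite.

We first fix some notation. A \emph{box} is a product of finite intervals of $\Z$, viewed as a subgraph of $\Z^d$ with edge set $E(\Lambda)$. It is \emph{$\kappa$-regular} if its longest side is at most $\kappa$ times its shortest side, sides being measured in numbers of vertices. We write $\Lambda_n=[-n,n]^d\cap\Z^d$ and $\partial\Lambda_n=\Lambda_n\setminus\Lambda_{n-1}$. Distances are $\ell^\infty$ distances. An edge is identified with the set of its two endpoints, and $+$ denotes the symmetric difference of sets.

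\paragraph{The Ising model and its loop representation.} Let $G=(V,E)$ be a finite connected graph with weights $x_g>0$, $g\in E$. For $\eta\subset E$, let $\partial\eta$ be the set of vertices of odd degree in $\eta$. For $S\subset V$ \emph{even} (that is, of even cardinality), set
\[
Z^S_G:=\sum_{\eta\subset E:\ \partial\eta=S}x^\eta,\qquad x^\eta:=\prod_{g\in\eta}x_g .
\]
The \emph{loop model with sources $S$} is the probability measure $\ell^S_G$ giving mass $x^\eta/Z^S_G$ to each $\eta$ with $\partial\eta=S$. We drop $G$ when it is clear from the context. If $x_g=\tanh J_g$ with $J_g\in(0,\infty]$, the high-temperature expansion gives
\[
\langle\sigma_S\rangle_G=Z^S_G/Z^\emptyset_G ,
\]
where $\sigma_S=\prod_{v\in S}\sigma_v$ and $\langle\cdot\rangle_G$ is the Ising model with couplings $J_g$ and free boundary conditions. We write $\langle\cdot\rangle_{G,\beta}$ when $J\equiv\beta$, and $\beta_c=\beta_c(d)$ for the critical point on $\Z^d$.

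\paragraph{Random currents.} For finite couplings, the random current with sources $S$ is obtained from $\eta\sim\ell^S_G$ by sampling, independently for each edge $g$, a Poisson variable of parameter $J_g$ conditioned to be odd if $g\in\eta$ and even otherwise. Statements about mixing therefore pass from loops to currents.

\medskip

We say that the weights are \emph{$\beta$-admissible} if
\[
\tanh\beta\leq x_g\leq 1/\tanh\beta\qquad\text{for every edge }g .
\]
This includes all couplings $J_g\in[\beta,\infty]$, and in particular the plus boundary condition. For two edges $e,f$ and an even set $S$, define
\[
D_{e,f}(S):=\log\frac{Z^{S}\,Z^{S+e+f}}{Z^{S+e}\,Z^{S+f}} .
\]
This quantity measures how much adding sources at $f$ changes the cost of adding sources at $e$. Our main result is the following.

\begin{Thm}[Supercritical sharpness with arbitrary sources]\label{thm:main}
Let $d\geq3$, $\beta>\beta_c$ and $\kappa\geq1$. There exist $c,C>0$ such that, for every $\kappa$-regular box $\Lambda$, all $\beta$-admissible weights, every even set $S\subset\Lambda$ and all $e,f\in E(\Lambda)$,
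\begin{equation}\label{eq:main}
|D_{e,f}(S)|\leq C\exp(-c\dist(e,f)).
\end{equation}
For $0<\beta\leq\beta_c$ there are no such constants, even for cubes.
\end{Thm}

The edges $e$ and $f$ may lie on the boundary of $\Lambda$, so that \eqref{eq:main} is a strong mixing statement.

\begin{Rem}
Theorem~\ref{thm:main} extends the mixing results of \cite{GPPS26}, but not their percolation result. We do not prove local uniqueness for the double random current with bulk sources. The theorem also says nothing about $d=2$, where Bodineau's theorem is not available.
\end{Rem}

\paragraph{Consequences.} Let $\langle\cdot\rangle^+_{\Lambda_N}$ be the Ising model in $\Lambda_N$ with plus boundary conditions. Up to normalisation, inserting $\sigma_S$ is the same as applying the field $i\pi/2$ on $S$.

\begin{Coro}[Truncated correlations]\label{cor:truncated}
Let $d\geq3$ and $\beta>\beta_c$. There exist $c,C>0$ such that, for all couplings $J_g\geq\beta$, every $N\geq1$, every $S\subset\Lambda_N$ and all $y,z\in\Lambda_N$,
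\[
\left|\log\frac{\langle\sigma_S\rangle^+_{\Lambda_N}\langle\sigma_S\sigma_y\sigma_z\rangle^+_{\Lambda_N}}{\langle\sigma_S\sigma_y\rangle^+_{\Lambda_N}\langle\sigma_S\sigma_z\rangle^+_{\Lambda_N}}\right|\leq Ce^{-c|y-z|}.
\]
\end{Coro}

The case $S=\emptyset$, $J\equiv\beta$ is the exponential decay theorem of \cite{DGR20}.

Now fix weights on all the edges of $\Z^d$ and a set $S\subset\Z^d$, finite or infinite. A \emph{Gibbs measure with sources $S$} is a probability measure on $\{\eta\subset E(\Z^d):\partial\eta=S\}$ such that, for every $N$, the conditional law of $\eta\cap E(\Lambda_N)$ given $\eta':=\eta\setminus E(\Lambda_N)$ is $\ell^{S'}_{\Lambda_N}$, where $S'=(S+\partial\eta')\cap\Lambda_N$.

\begin{Coro}[Uniqueness and ratio mixing]\label{cor:mixing}
Let $d\geq3$ and $\beta>\beta_c$. There exist $c,n_0>0$ such that the following holds for all $\beta$-admissible weights and every $S\subset\Z^d$. There is exactly one Gibbs measure $\ell^S$ with sources $S$. For $n\geq n_0$ and events $F,F'$ depending respectively on $E(\Lambda_n)$ and on the complement of $E(\Lambda_{2n})$,
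\[
\big|\ell^S[F\cap F']-\ell^S[F]\,\ell^S[F']\big|\leq e^{-cn}\,\ell^S[F]\,\ell^S[F'] .
\]
When $x_g=\tanh J_g<1$ for all $g$, the same inequality holds for the associated random current.
\end{Coro}

Our last result concerns Wegner's gauge theory \cite{Weg71} on $\Z^3$. A configuration $A$ assigns a value $A_l\in\{\pm1\}$ to each link $l$ of $\Z^3$, and $A_p$ is the product of the four link variables around the plaquette $p$. Let $R\subset\mathbb R^3$ be a product of three nondegenerate compact intervals with integer endpoints. Let $V(R)$ and $P(R)$ be the sets of links and of plaquettes contained in $R$ but not in its boundary. Given real couplings $(K_p)$ and a configuration $\xi$, let $\mu^\xi_R$ be the probability measure
\[
\mu^\xi_R[A]\ \propto\ \exp\Big(\sum_{p\in P(R)}K_pA_p\Big)\,\mathbf 1\{A=\xi\text{ outside }V(R)\}.
\]
The deconfinement point $K_c$ of the homogeneous model is given by $e^{-2K_c}=\tanh\beta_c(3)$. We write $A^l$ for $A$ with the link $l$ flipped, and $\Ent_\mu(F)=\mu[F\log F]-\mu[F]\log\mu[F]$.

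\begin{Thm}[Gauge theory with arbitrary couplings]\label{thm:gauge}
Let $K>0$. The following two statements are equivalent.
\begin{enumerate}
\item[(i)] $K<K_c$.
\item[(ii)] There exists $C>0$ such that, for every cube $R$, all couplings $K_p\in[-K,K]$, every boundary condition $\xi$ and every function $F$,
\begin{equation}\label{eq:lsi}
\Ent_{\mu^\xi_R}(F^2)\leq C\sum_{l\in V(R)}\mu^\xi_R\big[(F(A^l)-F(A))^2\big].
\end{equation}
\end{enumerate}
\end{Thm}

By the usual bound on the mixing time in terms of the logarithmic Sobolev constant \cite{DS96}, for $K<K_c$ the continuous-time Glauber dynamics in a cube of side $n$ mixes in time $O(\log n)$. This holds for every realisation of the couplings. For fast and slow mixing of the model with homogeneous couplings, see \cite{Mal26,SPKL26}.

\medskip
\noindent\textbf{Description of the proof.} The two products $Z^SZ^{S+e+f}$ and $Z^{S+e}Z^{S+f}$ are partition functions of two replicas $\sigma,\sigma'$. We change variables to $\sigma$ and $\tau=\sigma\sigma'$, and perform a high-temperature expansion in $\sigma$ only. Both products are then sums over the same subgraphs, whose odd vertices are the four endpoints of $e$ and $f$. The set $S$ appears only through a factor $\tau_S$. This change of variables is classical \cite{Gin70,Leb74}, and it is closely related to the description of the XOR-Ising model by double random currents, see \cite{Lis22}.

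The new step is to fix only the components of the subgraph that meet $e\cup f$, and to undo the expansion everywhere else. What remains is a ferromagnet in which $\tau$ is constant on each of these components. In this ferromagnet the two products become $\langle\tau_S\rangle$ and $\langle\tau_S\tau_a\tau_b\rangle$, where $e=\{a,b\}$. Griffiths' second inequality compares them in both directions, with an error that depends on $\langle\tau_a\tau_b\rangle$ and not on $S$. If $a$ and $b$ lie in different components, both components reach $f$, so both cross many disjoint slabs. In each slab, Bodineau's theorem provides a coupling of order one between them. Hence $\langle\tau_a\tau_b\rangle$ is exponentially close to $1$. The use of disjoint slabs goes back to Chayes, Chayes and Newman \cite{CCN87}.

In contrast with \cite{DGR20,GPPS26}, we never estimate a connection probability of the double random current. In particular we do not need to compare such probabilities for different sources. The comparison used in \cite{GPPS26} requires the explored cluster to avoid the sources.

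\section{Preliminaries}

\subsection{Correlation inequalities}

By a \emph{ferromagnet} we mean a probability measure on finitely many $\pm1$ variables with weight $\prod_k(1+y_k\chi_k)$, where $y_k\in[0,1]$ and each $\chi_k$ is a product of some of the variables.

\begin{Prop}[Griffiths' inequalities \cite{Gri67,KS68,Gin70}]\label{prop:griffiths}
In a ferromagnet, for all products of variables $\chi$ and $\chi'$, one has $\langle\chi\rangle\geq0$ and $\langle\chi\chi'\rangle\geq\langle\chi\rangle\langle\chi'\rangle$. Moreover, $\langle\chi\rangle$ is nondecreasing in each $y_k$.
\end{Prop}

We will often use two consequences for the Ising model. First, $\langle\sigma_u\sigma_w\rangle\geq\langle\sigma_u\sigma_v\rangle\langle\sigma_v\sigma_w\rangle$. Second, $\langle\sigma_u\sigma_v\rangle\geq t^m$ if $u$ and $v$ are joined by a path of $m$ edges of weight at least $t$.

\subsection{Long-range order in slabs}

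The following is Bodineau's theorem, translated from random cluster connectivities to spin correlations by the Edwards--Sokal coupling. See also \cite{Sev24} for a short proof.

\begin{Thm}[\cite{Bod05}]\label{thm:bodineau}
Let $d\geq3$ and $\beta>\beta_c$. There exist an odd integer $L$ and $\theta_0>0$ such that, for every odd $M\geq L$ and all $u,v$ in the box $\Sigma=[1,L]^{d-2}\times[1,M]^2$,
\[
\langle\sigma_u\sigma_v\rangle_{\Sigma,\beta}\geq\theta_0 .
\]
\end{Thm}

From now on, whenever $\beta>\beta_c$ is given, $L$ denotes this integer and $t:=\tanh\beta$. A \emph{$\kappa$-regular slab} is a box $I\times B$, where $I$ is an interval of $L$ integers and $B\subset\Z^{d-1}$ is a $\kappa$-regular box.

\begin{Lem}\label{lem:slab}
For every $\kappa\geq1$ there exists $\theta(\kappa)>0$ such that $\langle\sigma_u\sigma_v\rangle_{\Sigma,\beta}\geq\theta(\kappa)$ for every $\kappa$-regular slab $\Sigma$ and all $u,v\in\Sigma$.
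\end{Lem}

\begin{proof}
Let $m$ be the shortest side of $B$. If $m\leq L+1$, the slab has bounded diameter, and we use a single path. Otherwise, let $M\geq L$ be the largest odd integer not exceeding $m$, so that $M-1\geq m/3$. Consider two vertices of $\Sigma$ that differ in only one coordinate, and by at most $M-1$. They lie in a common copy of $[1,L]^{d-2}\times[1,M]^2$ contained in $\Sigma$, so their correlation is at least $\theta_0$. Any two vertices of $\Sigma$ are linked by at most $d(3\kappa+1)$ such steps.
\end{proof}

\subsection{Three elementary identities}

\paragraph{Inverting weights.} Let $F=\{g:x_g>1\}$ and $\tilde x_g=\min(x_g,1/x_g)$. Then $x^\eta=x^F\,\tilde x^{\eta+F}$. Hence, with a tilde denoting the weights $\tilde x$,
\begin{equation}\label{eq:invert}
Z^S=x^F\,\tilde Z^{S+\partial F}\qquad\text{and}\qquad D_{e,f}(S)=\tilde D_{e,f}(S+\partial F).
\end{equation}
Thus a bound that is uniform in the sources only needs to be proved for weights at most $1$.

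\paragraph{Covariances.} Let $X_e(\eta)$ be equal to $1/x_e$ if $e\in\eta$ and to $x_e$ otherwise. The bijection $\eta\mapsto\eta+\{e\}$ gives $Z^{S+e}/Z^S=\ell^S[X_e]$, and similarly $Z^{S+e+f}/Z^S=\ell^S[X_eX_f]$ for $e\neq f$. Therefore
\begin{equation}\label{eq:cov}
e^{D_{e,f}(S)}-1=\frac{\Cov_{\ell^S}(X_e,X_f)}{\ell^S[X_e]\,\ell^S[X_f]}\qquad(e\neq f).
\end{equation}
The first identity also shows that, for $\beta$-admissible weights and all $e,f,S$,
\begin{equation}\label{eq:trivial}
|D_{e,f}(S)|\leq2\log(1/t).
\end{equation}

\paragraph{Telescoping.} For sets of edges $P,Q$, let
\[
D_{P,Q}(S):=\log\frac{Z^S\,Z^{S+\partial P+\partial Q}}{Z^{S+\partial P}\,Z^{S+\partial Q}} .
\]
Adding the edges of $P$ and $Q$ one at a time writes $D_{P,Q}(S)$ as a sum of terms $D_{e,f}(S_{e,f})$, one for each $(e,f)\in P\times Q$, where the $S_{e,f}$ are even sets. Hence
\begin{equation}\label{eq:telescope}
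|D_{P,Q}(S)|\leq\sum_{e\in P}\sum_{f\in Q}\ \max_{S'\text{ even}}|D_{e,f}(S')| .
\end{equation}

\section{Proof of Theorem~\ref{thm:main}}

The proof rests on two propositions. The first is a correlation inequality on a general graph. The second is a geometric statement about slabs.

Let $G=(V,E)$ have weights in $(0,1]$, and let $W,W'\subset V$ be disjoint. A \emph{bridge} between $W$ and $W'$ is one of the following two objects.
\begin{itemize}
\item An edge $g$ joining $W$ to $W'$. Its \emph{strength} is $x_g^2$.
\item A set $Q\subset V\setminus(W\cup W')$, together with an edge $g$ joining $W$ to some $u\in Q$ and an edge $g'$ joining $W'$ to some $v\in Q$. Its \emph{strength} is $x_g^2x_{g'}^2\langle\sigma_u\sigma_v\rangle_Q^2$, where $\langle\cdot\rangle_Q$ is the Ising model on the subgraph induced by $Q$.
\end{itemize}
Bridges are \emph{disjoint} if their sets $Q$ are disjoint and their edges $g,g'$ are all distinct.

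\begin{Prop}[Two-replica inequality]\label{prop:replica}
Let $G$ be a finite connected graph with weights in $(0,1]$. Let $e,f$ be edges with four distinct endpoints, and let $s>0$. Assume that, for every pair of disjoint connected sets $W,W'$, each containing an endpoint of $e$ and an endpoint of $f$, there are disjoint bridges between $W$ and $W'$ whose strengths add up to at least $s$. Then, for every even $S\subset V$,
\[
|D_{e,f}(S)|\leq-\log\tanh s .
\]
\end{Prop}

The hypothesis does not involve $S$. The proof is given in Section~\ref{sec:replica}.

\begin{Prop}[Bridges in slabs]\label{prop:bridge}
Let $d\geq3$, $\beta>\beta_c$ and $\kappa\geq1$. There exists $y>0$ with the following property. In every $\kappa$-regular slab $\Sigma$ with weights in $[t,1]$, any two disjoint nonempty sets $W,W'\subset\Sigma$ are joined by a bridge, contained in $\Sigma$, of strength at least $y$.
\end{Prop}

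The proof is given in Section~\ref{sec:bridge}. Together, the two propositions give the following estimate. It is slightly more flexible than Theorem~\ref{thm:main}, because the weights are only constrained in a layer separating the two edges.

\begin{Prop}\label{prop:layer}
Let $d\geq3$, $\beta>\beta_c$ and $\kappa\geq1$. There exist $c,r_0>0$ such that the following holds. Let $\Lambda=I\times B$, with $I$ an interval and $B\subset\Z^{d-1}$ a $\kappa$-regular box. Let $u,v\in I$ with $v-u\geq r_0$. Assume that all the weights are positive, and that $x_g\in[t,1/t]$ for every edge $g\subset\{u<z_1<v\}$. Then, for all edges $e\subset\{z_1\leq u\}$ and $f\subset\{z_1\geq v\}$ and every even $S\subset\Lambda$,
\[
|D_{e,f}(S)|\leq e^{-c(v-u)} .
\]
\end{Prop}

\begin{proof}
By \eqref{eq:invert}, we may assume that all the weights are at most $1$. The layer $\{u<z_1<v\}$ contains $k=\lfloor(v-u-1)/L\rfloor$ disjoint slabs $\Sigma_j=I_j\times B$. Let $W,W'$ be as in Proposition~\ref{prop:replica}. Both are connected and meet both $e$ and $f$, so both meet every $\Sigma_j$. Proposition~\ref{prop:bridge}, applied to $W\cap\Sigma_j$ and $W'\cap\Sigma_j$, gives a bridge between $W$ and $W'$ inside $\Sigma_j$ of strength at least $y$. These $k$ bridges are disjoint. Proposition~\ref{prop:replica} now gives $|D_{e,f}(S)|\leq-\log\tanh(ky)$, which is at most $4e^{-2ky}$ when $ky\geq1$.
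\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\beta>\beta_c$. After a permutation and reflections of the coordinates, there are $u,v$ with $e\subset\{z_1\leq u\}$, $f\subset\{z_1\geq v\}$ and $v-u\geq\dist(e,f)-2$. If $\dist(e,f)\geq r_0+2$, we apply Proposition~\ref{prop:layer}. Otherwise, we use \eqref{eq:trivial}.

Now let $\beta\leq\beta_c$. The constant weight $\tanh\beta_c$ is $\beta$-admissible, and we work with it. Let $\mathbf e_1$ be the first basis vector, and for $m\geq1$ set
\begin{equation}\label{eq:test}
S=\{0,m\mathbf e_1\},\qquad e=\{-\mathbf e_1,0\},\qquad f=\{m\mathbf e_1,(m+1)\mathbf e_1\}.
\end{equation}
Let $h(m)=\langle\sigma_0\sigma_{m\mathbf e_1}\rangle_{\Z^d,\beta_c}$. In the cube $\Lambda_N$, as $N\to\infty$,
\[
D_{e,f}(S)\longrightarrow\log h(m)-2\log h(m+1)+\log h(m+2).
\]
If \eqref{eq:main} were true, these second differences would decay exponentially in $m$. We would then have $\log h(m)=am+b+o(1)$ for some real numbers $a,b$. This contradicts the classical bounds $c\,m^{1-d}\leq h(m)\leq C\,m^{2-d}$ \cite{Sim80,MMS77,FSS76}, since the lower bound forces $a\geq0$ and the upper bound forces $a<0$.
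\end{proof}

\section{Proof of the two-replica inequality}\label{sec:replica}

\begin{proof}[Proof of Proposition~\ref{prop:replica}]
Write $e=\{a,b\}$, and let $\E$ denote the uniform average over all the $\pm1$ variables that appear. Recall that $Z^S=\E[\sigma_S\prod_g(1+x_g\sigma_g)]$.

\smallskip
$\bullet$ \textbf{Step 1: expansion in one of the two variables.} Take two replicas $\sigma$ and $\sigma'=\sigma\tau$. The weight of an edge is
\begin{equation}\label{eq:edge}
(1+x_g\sigma_g)(1+x_g\sigma_g\tau_g)=(1+x_g^2\tau_g)+x_g(1+\tau_g)\,\sigma_g .
\end{equation}
We expand the product over the edges and average over $\sigma$. For all even sets $S_1,S_2$, this gives
\begin{equation}\label{eq:expansion}
Z^{S_1}Z^{S_2}=\sum_{\zeta\subset E:\ \partial\zeta=S_1+S_2}\E\Big[\tau_{S_2}\prod_{g\in\zeta}x_g(1+\tau_g)\prod_{g\notin\zeta}(1+x_g^2\tau_g)\Big].
\end{equation}
We use this formula with $(S_1,S_2)=(S+e+f,S)$ and with $(S_1,S_2)=(S+f,S+e)$. In both cases $S_1+S_2=e\cup f$.

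\smallskip
$\bullet$ \textbf{Step 2: partial resummation.} Let $\Gamma$ be the set of all $\gamma\subset E$ such that $\partial\gamma=e\cup f$ and every connected component of $\gamma$ meets $e\cup f$. Let $V(\gamma)$ be the set of endpoints of the edges of $\gamma$. Every $\zeta$ with $\partial\zeta=e\cup f$ decomposes uniquely as $\zeta=\gamma\cup\zeta'$. Here $\gamma\in\Gamma$, and $\zeta'$ is an arbitrary set of edges with $\partial\zeta'=\emptyset$ in the subgraph induced by $V\setminus V(\gamma)$. We fix $\gamma$ and sum over $\zeta'$, which amounts to reading \eqref{eq:edge} backwards on that subgraph. Then \eqref{eq:expansion} becomes $\sum_{\gamma\in\Gamma}\E[\tau_{S_2}w_\gamma]$, where
\begin{equation}\label{eq:weight}
w_\gamma:=\prod_{g\in\gamma}x_g(1+\tau_g)\prod_{\substack{g\notin\gamma\\ g\cap V(\gamma)\neq\emptyset}}(1+x_g^2\tau_g)\prod_{g\cap V(\gamma)=\emptyset}(1+x_g\sigma_g)(1+x_g\sigma_g\tau_g).
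\end{equation}
Up to a positive constant, $w_\gamma$ is the weight of a ferromagnet in the variables $(\tau_v)_{v\in V}$ and $(\sigma_v)_{v\notin V(\gamma)}$. Denote this ferromagnet by $\langle\cdot\rangle_\gamma$, and let $N_\gamma=\E[w_\gamma]>0$. Neither depends on $S$. We have shown that
\begin{equation}\label{eq:two sums}
Z^SZ^{S+e+f}=\sum_{\gamma\in\Gamma}N_\gamma\langle\tau_S\rangle_\gamma,
\qquad
Z^{S+e}Z^{S+f}=\sum_{\gamma\in\Gamma}N_\gamma\langle\tau_S\tau_a\tau_b\rangle_\gamma .
\end{equation}

\smallskip
$\bullet$ \textbf{Step 3: removing the sources.} Since $(\tau_a\tau_b)^2=1$, Proposition~\ref{prop:griffiths} gives both
\[
\langle\tau_S\tau_a\tau_b\rangle_\gamma\geq\langle\tau_S\rangle_\gamma\langle\tau_a\tau_b\rangle_\gamma
\qquad\text{and}\qquad
\langle\tau_S\rangle_\gamma\geq\langle\tau_S\tau_a\tau_b\rangle_\gamma\langle\tau_a\tau_b\rangle_\gamma .
\]
All the terms in \eqref{eq:two sums} are nonnegative. Consequently,
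\[
|D_{e,f}(S)|\leq-\log\min_{\gamma\in\Gamma}\langle\tau_a\tau_b\rangle_\gamma ,
\]
and it remains to prove that $\langle\tau_a\tau_b\rangle_\gamma\geq\tanh s$ for every $\gamma\in\Gamma$.

\smallskip
$\bullet$ \textbf{Step 4: bridges in parallel.} The first product in \eqref{eq:weight} forces $\tau$ to be constant on each component of $\gamma$. If $a$ and $b$ lie in the same component, then $\langle\tau_a\tau_b\rangle_\gamma=1$. Suppose that they do not. Each component contains an even number of vertices of odd degree. Hence $\gamma$ has exactly two components, with vertex sets $W\ni a$ and $W'\ni b$, and each of them contains one endpoint of $f$.

Take disjoint bridges between $W$ and $W'$, with strengths $y_1,\dots,y_k$ satisfying $\sum_jy_j\geq s$. Their edges $g,g'$ do not belong to $\gamma$ and meet $V(\gamma)=W\cup W'$, so they appear in the second product of \eqref{eq:weight}. The edges inside their sets $Q$ appear in the third product. We delete all the other factors of the second and third products. By Proposition~\ref{prop:griffiths}, this can only decrease $\langle\tau_a\tau_b\rangle_\gamma$.

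A bridge made of one edge $g$ now contributes the factor $1+x_g^2\tau_a\tau_b$. For a bridge $(Q,g,g')$, the variables $\sigma$ and $\sigma\tau$ on $Q$ carry the weight of two independent Ising models on $Q$. For these, $\tau_u$ and $\tau_v$ have mean $0$, and $\tau_u\tau_v$ has mean $\langle\sigma_u\sigma_v\rangle_Q^2$. Summing $(1+x_g^2\tau_a\tau_u)(1+x_{g'}^2\tau_b\tau_v)$ over the variables in $Q$ therefore gives a constant multiple of
\[
1+x_g^2x_{g'}^2\langle\sigma_u\sigma_v\rangle_Q^2\,\tau_a\tau_b .
\]
So, after the deletion, the pair $(\tau_a,\tau_b)$ has weight $\prod_j(1+y_j\tau_a\tau_b)$. The mean $m$ of $\tau_a\tau_b$ under this weight satisfies
\[
\frac{1-m}{1+m}=\prod_{j=1}^k\frac{1-y_j}{1+y_j}\leq e^{-2s}.
\]
That is, $m\geq\tanh s$.
\end{proof}

\section{Construction of the bridges}\label{sec:bridge}

The sets $W$ and $W'$ are arbitrary, so their complement may be badly connected. However, a closest pair of points always leaves room for an empty regular slab between them.

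\begin{proof}[Proof of Proposition~\ref{prop:bridge}]
Write $\Sigma=I\times B$ with $B=\prod_{i=2}^d[1,n_i]$, and let $\pi:\Sigma\to B$ be the projection. Choose $p\in W$ and $q\in W'$ minimising $\rho:=|\pi p-\pi q|$.

Assume first that $\rho\leq1$. Then $p$ and $q$ are joined in $\Sigma$ by a path of at most $L+d$ edges. This path contains a subpath from $W$ to $W'$ whose inner vertices avoid $W\cup W'$. The subpath is a bridge of strength at least $t^{2(L+d)}$.

Assume now that $\rho\geq2$, and consider the box
\[
B':=\{z\in B:\ |z-\pi p|\leq\rho-1,\ |z-\pi q|\leq\rho-1\}.
\]
By the minimality of $\rho$, the slab $Q_0:=I\times B'$ meets neither $W$ nor $W'$. If $p_i\leq q_i$, the $i$-th side of $B'$ is the interval
\[
\big[\max(q_i-\rho+1,1),\ \min(p_i+\rho-1,n_i)\big],
\]
and the case $p_i>q_i$ is symmetric. Since $q_i-p_i\leq\rho$, this interval contains at least $\min(\rho-1,n_i)$ and at most $2\rho-1$ integers, and it is within distance $1$ of both $p_i$ and $q_i$. Moreover, $\rho\leq\max_jn_j\leq\kappa n_i$. Hence all the sides of $B'$ lie between $\rho/(2\kappa)$ and $2\rho$, and $Q_0$ is a $4\kappa$-regular slab.

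Choose $\tilde p\in Q_0$ with $\tilde p_1=p_1$ and $|\pi\tilde p-\pi p|\leq1$, and follow a shortest lattice path from $\tilde p$ to $p$. This path stays in $\Sigma$ and has at most $d-1$ edges. All its vertices project within distance $1$ of $\pi p$. Since $\rho\geq2$, it avoids $W'$. Let $g$ be the edge by which it first enters $W$, and let $u$ be the vertex just before. Define $g'$ and $v$ in the same way from $q$. Let $Q$ be the union of $Q_0$ and of the two initial segments ending at $u$ and $v$. Then $(Q,g,g')$ is a bridge. By Proposition~\ref{prop:griffiths} and Lemma~\ref{lem:slab},
\[
\langle\sigma_u\sigma_v\rangle_Q\geq t^{2d}\,\theta(4\kappa).
\]
Its strength is therefore at least $t^{4d+4}\theta(4\kappa)^2$.
\end{proof}

\section{Proof of the consequences}

\subsection{Truncated correlations and mixing}

\begin{proof}[Proof of Corollary~\ref{cor:truncated}]
We work in $\Lambda_{N+1}$. Give weight $1$ to the edges with both endpoints in $\partial\Lambda_{N+1}$, and weight $\tanh J_g$ to the others. These weights are $\beta$-admissible, and they force the boundary spins to be equal. Thus $\langle\sigma_A\rangle^+_{\Lambda_N}=Z^{A+T}/Z^\emptyset$ for every $A\subset\Lambda_N$ and every $T\subset\partial\Lambda_{N+1}$ such that $A+T$ is even.

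By symmetry we may assume that $z_1-y_1=|y-z|$. Let $P$ be the straight path from $y$ to $\partial\Lambda_{N+1}$ in the direction $-\mathbf e_1$, and let $Q$ be the straight path from $z$ to $\partial\Lambda_{N+1}$ in the direction $\mathbf e_1$. The logarithm to be bounded is $D_{P,Q}(S+T)$, for any $T\subset\partial\Lambda_{N+1}$ making $S+T$ even. By \eqref{eq:telescope} and Theorem~\ref{thm:main}, its absolute value is at most $C\sum_{i,j\geq0}e^{-c(|y-z|+i+j)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mixing}]
We first prove a finite-volume statement. Let $N-n>r_0$, and let $S_1,S_2\subset\Lambda_N$ be even sets with $S_1+S_2\subset\partial\Lambda_N$. We claim that, for every $\alpha\subset E(\Lambda_n)$,
\begin{equation}\label{eq:finite mixing}
\ell^{S_2}_{\Lambda_N}[\eta\cap E(\Lambda_n)=\alpha]\leq e^{\delta}\,\ell^{S_1}_{\Lambda_N}[\eta\cap E(\Lambda_n)=\alpha],\qquad\delta:=CN^{2d}e^{-c(N-n)}.
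\end{equation}

The graph induced by $\partial\Lambda_N$ is connected, so $S_1+S_2=\partial Q$ for a set $Q$ of edges of that graph. Let $Z_\varepsilon$ denote the partition functions in $\Lambda_N$ when the weights on $E(\Lambda_n)$ are replaced by $\varepsilon>0$. Every edge of $Q$ is separated from $\Lambda_n$, in some coordinate direction, by a layer of width $N-n-1$ in which the weights are unchanged. Let $\alpha,\alpha'\subset E(\Lambda_n)$. We apply Proposition~\ref{prop:layer} and \eqref{eq:telescope} with $P=\alpha+\alpha'$, and obtain
\[
Z_\varepsilon^{S_2+\partial\alpha}\,Z_\varepsilon^{S_1+\partial\alpha'}\leq e^\delta\,Z_\varepsilon^{S_1+\partial\alpha}\,Z_\varepsilon^{S_2+\partial\alpha'},
\]
uniformly in $\varepsilon$. As $\varepsilon\to0$, the quantity $x^\alpha Z_\varepsilon^{S_i+\partial\alpha}$ tends to the total weight of the configurations $\eta$ with $\partial\eta=S_i$ and $\eta\cap E(\Lambda_n)=\alpha$. We multiply by $x^\alpha x^{\alpha'}$, let $\varepsilon\to0$ and sum over $\alpha'$. This gives \eqref{eq:finite mixing}.

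Now fix $S\subset\Z^d$. For each $N$, choose an even set $S_N\subset\Lambda_N$ that coincides with $S$ on $\Lambda_{N-1}$. Any subsequential limit of the measures $\ell^{S_N}_{\Lambda_N}$ is a Gibbs measure with sources $S$. Under any such Gibbs measure, the conditional law in $\Lambda_N$ given the outside is $\ell^{S'}_{\Lambda_N}$, where $S'$ coincides with $S$ on $\Lambda_{N-1}$. Letting $N\to\infty$ in \eqref{eq:finite mixing} gives uniqueness, and taking $N=2n$ gives the mixing inequality. This inequality extends by linearity to nonnegative functions in place of $F$ and $F'$. Since the current is obtained from $\eta$ independently edge by edge, the inequality holds for the current too.
\end{proof}

\subsection{The gauge theory}

We begin by recalling Wegner's duality. Let $\Lambda(R)$ be the box whose vertices are the unit cubes of $R$, two of them being joined by an edge when they share a plaquette. Its edge set is identified with $P(R)$. For $A$ equal to $\xi$ outside $V(R)$, set $\eta(A)=\{p\in P(R):A_p=-1\}$. The product of $A_p$ over the six faces of a unit cube equals $1$. Hence $\partial\eta(A)=S(\xi)$, where $S(\xi)$ is the set of unit cubes having an odd number of faces $p$ on the boundary of $R$ with $\xi_p=-1$.

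Flipping a link of $V(R)$ adds a unit square of $\Lambda(R)$ to $\eta(A)$. Every unit square arises in this way, and unit squares generate the cycle space of a box. So $A\mapsto\eta(A)$ maps onto $\{\eta:\partial\eta=S(\xi)\}$, and its fibres all have the same size. With $x_p=e^{-2K_p}$, it follows that $\eta(A)$ has law $\ell^{S(\xi)}_{\Lambda(R)}$ under $\mu^\xi_R$, and that
\begin{equation}\label{eq:duality}
\sum_{A:\,A=\xi\text{ outside }V(R)}\exp\Big(\sum_{p\in P(R)}K_pA_p\Big)=c_R\,Z^{S(\xi)}_{\Lambda(R)},
\end{equation}
where $c_R$ does not depend on $\xi$. If $|K_p|\leq K<K_c$, these weights are $\beta$-admissible for the value $\beta>\beta_c$ defined by $\tanh\beta=e^{-2K}$.

The passage from spatial mixing to a logarithmic Sobolev inequality is due to \cite{SZ92,MO94,LY93}. We follow the recursion of Cesi \cite{Ces01} and Dai Pra, Paganoni and Posta \cite{DPP02}. We give the details because our mixing estimate is only available in boxes with regular cross-sections.

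\begin{proof}[Proof of Theorem~\ref{thm:gauge}]
Assume that $K<K_c$. Let $\mathcal R$ be the family of all $R$ whose longest side is at most three times the shortest. Let $\lambda(R)$ be the best constant in \eqref{eq:lsi}, uniformly over $\xi$ and over couplings in $[-K,K]$. We prove in Steps 1--3 that $\lambda$ is bounded on $\mathcal R$.

\smallskip
$\bullet$ \textbf{Step 1: two overlapping blocks.} Let $R=[0,n]\times R'\in\mathcal R$, where $n$ is the longest side and is large. Let $0<u<v<n$ be integers with $v-u=\lfloor\sqrt n\rfloor$. Set
\[
R_1=[0,v]\times R',\qquad R_2=[u,n]\times R',\qquad M=[u,v]\times R'.
\]
Then $V(R)$ is the disjoint union of $U_-:=V(R)\setminus V(R_2)$, $V(M)$ and $U_+:=V(R)\setminus V(R_1)$. Write $\mu=\mu^\xi_R$, and let $\alpha_\pm$ denote the restriction of the configuration to $U_\pm$. A plaquette of $P(R)\setminus P(M)$ is contained either in $\{z_1\leq u\}$ or in $\{z_1\geq v\}$. Summing over the links of $V(M)$ and using \eqref{eq:duality} in $M$, we get
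\[
\mu[\alpha_-,\alpha_+]=w_-(\alpha_-)\,w_+(\alpha_+)\,Z^{S(\alpha_-,\alpha_+)}_{\Lambda(M)}
\]
for some positive functions $w_\pm$.

Changing $\alpha_-$ adds to the sources an even subset of the first layer of $\Lambda(M)$, which does not depend on $\alpha_+$. This subset equals $\partial P$ for some set $P$ of at most $2n^2$ edges of that layer. The same holds for $\alpha_+$ and the last layer. By Proposition~\ref{prop:layer} with $\kappa=3$ and by \eqref{eq:telescope},
\[
\left|\log\frac{\mu[\alpha_-,\alpha_+]\,\mu[\alpha'_-,\alpha'_+]}{\mu[\alpha_-,\alpha'_+]\,\mu[\alpha'_-,\alpha_+]}\right|\leq Cn^4e^{-c\sqrt n}
\]
for all $\alpha_\pm,\alpha'_\pm$. Clearing the denominator and summing over $\alpha'_\pm$ gives, for large $n$,
\begin{equation}\label{eq:blocks}
\big|\mu[\alpha_-,\alpha_+]-\mu[\alpha_-]\,\mu[\alpha_+]\big|\leq\tfrac1n\,\mu[\alpha_-]\,\mu[\alpha_+].
\end{equation}

\smallskip
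$\bullet$ \textbf{Step 2: factorisation of the entropy.} Let $H>0$ with $\mu[H]=1$, and let $H_\pm=\mu[H\mid\alpha_\pm]$. By the variational formula for the entropy,
\[
\Ent_\mu(H_-)+\Ent_\mu(H_+)=\mu[H\log(H_-H_+)]\leq\Ent_\mu(H)+\log\mu[H_-H_+].
\]
By \eqref{eq:blocks} and Pinsker's inequality,
\[
\mu[H_-H_+]-1=\mu[(H_--1)(H_+-1)]\leq\tfrac1n\,\mu\big[|H_--1|\big]\,\mu\big[|H_+-1|\big]\leq\tfrac2n\Ent_\mu(H).
\]
Also, $\Ent_\mu(H)=\Ent_\mu(H_\pm)+\mu[\Ent_{\mu[\cdot\mid\alpha_\pm]}(H)]$. Combining the three relations, we find
\begin{equation}\label{eq:factorisation}
\big(1-\tfrac2n\big)\Ent_\mu(H)\leq\mu\big[\Ent_{\mu[\cdot\mid\alpha_+]}(H)\big]+\mu\big[\Ent_{\mu[\cdot\mid\alpha_-]}(H)\big].
\end{equation}
This extends to all $H\geq0$ by homogeneity and continuity. The two conditional measures are the gauge theories in $R_1$ and in $R_2$, with suitable boundary conditions.

\smallskip
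$\bullet$ \textbf{Step 3: recursion.} For a set of links $U$, let $\mathcal E_U(F)=\sum_{l\in U}\mu[(F(A^l)-F(A))^2]$. Applying \eqref{eq:factorisation} to $H=F^2$ gives
\[
\big(1-\tfrac2n\big)\Ent_\mu(F^2)\leq\max\{\lambda(R_1),\lambda(R_2)\}\,\big(\mathcal E_{V(R)}(F)+\mathcal E_{V(M)}(F)\big).
\]
We use this for $k=\lfloor\sqrt n/4\rfloor$ intervals $[u,v]\subset[n/3,2n/3]$ with disjoint interiors. For each of them, $R_1$ and $R_2$ belong to $\mathcal R$ and have volume at most $\frac23|R|$. The $k$ sets $V(M)$ are disjoint. Averaging over the $k$ choices and using $n\geq|R|^{1/3}$, we obtain, for $|R|$ large,
\[
\lambda(R)\leq\big(1+C|R|^{-1/6}\big)\max\big\{\lambda(\tilde R):\tilde R\in\mathcal R,\ |\tilde R|\leq\tfrac23|R|\big\}.
\]
For bounded volume, $\mu^\xi_R$ has a density bounded above and below with respect to the uniform measure. So $\lambda$ is bounded there, by the perturbation lemma of Holley and Stroock \cite{HS87}. The product of the factors $1+C|R|^{-1/6}$ along a geometrically decreasing sequence of volumes is bounded. This proves (ii).

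\smallskip
$\bullet$ \textbf{Step 4: the converse.} Suppose that $K\geq K_c$ and that (ii) holds. Take a cube $R$ with $\Lambda(R)$ identified with $\Lambda_N$, and take $\xi\equiv1$. Let $K_p=-K_c$ on the plaquettes dual to the segment from $0$ to $m\mathbf e_1$, and $K_p=K_c$ elsewhere. As in \eqref{eq:invert}, adding this segment to $\eta(A)$ gives the loop model with weights $\tanh\beta_c$ and sources $S=\{0,m\mathbf e_1\}$.

The inequality \eqref{eq:lsi} implies a uniform spectral gap for the Glauber dynamics. By finite speed of propagation, this implies that covariances of local functions decay exponentially in the distance, with constants depending only on $K$ and the gap; see \cite[Chapter 8]{GZ03}. With $e,f$ as in \eqref{eq:test}, the identity \eqref{eq:cov} then gives $|D_{e,f}(S)|\leq Ce^{-cm}$ uniformly in $N$. We saw in the proof of Theorem~\ref{thm:main} that this is impossible.
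\end{proof}

\end{document}
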